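# Nonlinear sound fronts in a random gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a plane sound pulse of amplitude $\varepsilon^2$ for the compressible Euler equations in dimension $d\ge2$, in a gas whose temperature has stationary random fluctuations of size $\varepsilon$. Steepening and multiple scattering then act on the same time scale $\varepsilon^{-2}$. We prove that on this scale, for an individual realization of the medium, the front converges uniformly and with all its derivatives to the solution of a deterministic Burgers equation with an explicit nonlocal dissipation. For isotropic media this equation is globally regular, so the front remains free of shocks up to any multiple of its breaking time in the homogeneous gas.

**Keywords:** compressible Euler equations; waves in random media; kinetic limit; Burgers equation.

---

Consider the Euler equations of an ideal gas with adiabatic exponent $\gamma>1$,
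$$
\partial_t\varrho+\operatorname{div}(\varrho u)=0,\qquad \varrho(\partial_t+u\cdot\nabla)u+\nabla P=0,\qquad (\partial_t+u\cdot\nabla)P+\gamma P\operatorname{div}u=0, \tag{1}
$$
in $\mathbb R^d$, $d\ge 2$. A gas at rest under constant pressure is a steady solution, whatever its temperature. If the temperature is constant, a plane pulse of amplitude $\varepsilon^2$ breaks after a time of order $\varepsilon^{-2}$ [13]. If the temperature has random fluctuations of size $\varepsilon$, this is also the time in which a fixed fraction of the energy of the pulse is scattered.

The competition between these two effects is an old question, which arose in the study of bores and of sonic booms. Howe [11, 12] and Plotkin–George [18] obtained dissipative equations of Burgers type by formal closures. Ffowcs Williams–Howe [7] objected that the broadening of an averaged profile need not be seen in any single realization, and Benilov–Pelinovsky [2] argued that the mean field closure can be wrong for nonlinear waves. In one dimension the front does stay random, because its travel time does: see [9] for linear layered media and Fouque–Garnier–Nachbin [8] for a nonlinear problem. In higher dimension the kinetic time has been reached for linear equations, by Erdős–Yau [6], Lukkarinen–Spohn [14] and Black–Drogin–Hernández [4] among others. For a quasilinear equation in a multidimensional random medium we know of no earlier proof of an effective equation on this scale, nor of regularity past the breaking time. We prove both for the front of the pulse.

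Introduce the unknowns $(p,v,s)$ by
$$
\beta:=(\gamma P)^{\frac{\gamma-1}\gamma}=1+(\gamma-1)\varepsilon^2p,\qquad u=\varepsilon^2v,\qquad \theta:=(\gamma P)^{1/\gamma}/\varrho=1+\varepsilon V(x)+\varepsilon^2s .
$$
With $D=\partial_t+\varepsilon^2v\cdot\nabla$, the system (1) becomes
$$
Dp+\beta\operatorname{div}v=0,\qquad Dv+\theta\nabla p=0,\qquad Ds+\varepsilon\, v\cdot\nabla V=0. \tag{2}
$$
We fix a real $A_0\in C_c^\infty(\mathbb R)$ of arbitrary size and take
$$
(p,v,s)|_{t=0}=(A_0(x_1),A_0(x_1)e_1,0). \tag{3}
$$

The medium is a centered field $V(x)=\mathcal V[\xi(x+\cdot)]$, where $\xi$ is white noise on $\mathbb R^d$ and $\mathcal V$ is a Borel functional of the noise in the unit ball. We assume that, with deterministic constants,
$$
\|V\|_{W^{N,\infty}}\le C_N\ \ (N\ge0),\qquad |\partial^\alpha(V[\xi+h]-V[\xi])(x)|\le C\|h\|_{L^2(B(x,1))}\ \ (|\alpha|\le1). \tag{4}
$$
An example is $V=\varphi*\tanh(\varphi*\xi)$ with $\varphi\in C_c^\infty(B(0,1/2))$. The covariance $R(x)=\mathbb E V(x)V(0)$ is smooth and vanishes for $|x|\ge2$. The effective equation is
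$$
\partial_\tau A+\frac{\gamma+1}2A\,\partial_zA+\Sigma(-i\partial_z)A=0,\qquad A(0)=A_0, \tag{5}
$$
where
$$
\Sigma(k)=-\frac{ik}2\int_{\mathbb R^d}\frac{\eta_1^2\,\hat R(\eta-ke_1)}{|\eta|^2-(k+i0)^2}\,\frac{d\eta}{(2\pi)^d}.
$$

**Theorem 1.** *Let $A\in C([0,\tau_0];H^\infty(\mathbb R))$ solve (5). Fix integers $n\ge3$ and $N\ge0$, and set $T=\tau_0\varepsilon^{-2}$, $c_0=1+C_0$ and*
$$
\mathcal D_\varepsilon=\{(t,x):\ 0\le t\le T,\ \ x_1\ge t-\varepsilon^{-1}-c_0\varepsilon(T-t),\ \ |x_\perp|\le\varepsilon^{-n}-2t\}.
$$
*For small $\varepsilon$, with probability at least $1-\exp(-|\log\varepsilon|^{3/2})$, the problem (2)–(3) has a unique smooth solution in $\mathcal D_\varepsilon$, and there*
$$
\big|\partial_x^\alpha\big(p-A(\varepsilon^2t,x_1-t),\ v-A(\varepsilon^2t,x_1-t)e_1,\ s\big)\big|\le\varepsilon^{1/400},\qquad|\alpha|\le N.
$$
*If $\nu:=\frac18\int_{\mathbb R}R(x_1,0)\,dx_1>0$, then $A$ is global and $\tau_0$ is arbitrary. This holds for every nonzero isotropic $V$.*

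Thus in dimension $d\ge2$ the mean field closure is correct, and it describes single realizations with no random recentering. The set $\mathcal D_\varepsilon$ is a domain of determinacy which contains the front and a layer of depth $\varepsilon^{-1}$ behind it. We make no claim about the scattered waves further back, and we do not treat turbulent velocity fields. The exponent $1/400$ has not been optimized.

The proof compares the solutions in two nearby media. Their difference has $L^2$ norm of order one, which is not small enough for a concentration inequality. However, the part of this difference which keeps up with the front must be nearly independent of $x_\perp$, and for $d\ge2$ it is then small in $L^\infty$. This gives self-averaging. The equation for the mean follows by resampling the medium near one point.

Several tools come from earlier work. Bounding an interaction as an operator after integrating it along the free flow, and following a quadratic quantity through finite increments, are techniques used by Gubinelli [10] for the KdV equation. The use of the noncommutative Khintchine inequality for such an operator is taken from Black–Drogin–Hernández [3], who in [4] also combine concentration with a closed equation for the mean. Our weighted energy identity is a version of Alinhac's ghost weight [1], and the higher energies are of the type used by Métivier–Schochet [17].

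**Plan.** Sect. 1 reduces the problem to a moving slab and states the basic estimates. Sect. 2 contains the linear analysis in the slab. Sect. 3 proves self-averaging, closes the mean equation and concludes. The proofs of the lemmas of Sect. 1 are in the Appendix.

**Notations.** We write $x=(x_1,x_\perp)$, $z=x_1-t$ and $\theta_0=1+\varepsilon V$. The spatial $L^2$ norm is $\|\cdot\|$, the time variable comes first in $L^qL^2$, and $\operatorname{curl}v=(\partial_iv_j-\partial_jv_i)_{ij}$. We use the parameters
$$
\ell=\varepsilon^{-1}\log^2\varepsilon,\qquad\sigma=\varepsilon^{-2/3},\qquad L=\lceil\varepsilon^{-n-1}\rceil,\qquad c=1/300 .
$$
The *slab* is $\{|z|\le\ell\}$. Implicit constants are deterministic and independent of $\varepsilon$. Each estimate is asserted for $\varepsilon$ below a threshold depending on the same parameters as its constant.

A quantity is *negligible* if it is $O(\varepsilon^j)$ for every $j$. We write $a\preceq b$ if $a\le C_\kappa(\varepsilon^{-\kappa}b+\varepsilon^{1/\kappa})$ for every $\kappa>0$; for instance $\ell\preceq\varepsilon^{-1}$. A function is *tame* if, uniformly in time, $\|f\|_{H^j}\le C_j\varepsilon^{-C}$ for all $j$, with an exponent independent of $j$. By interpolation, tame functions satisfy
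$$
\|f\|_{H^j}\preceq\|f\|_{H^{-j}},\qquad\|f\|_{W^{j,\infty}}\preceq\|f\|_{L^\infty}. \tag{6}
$$
The same holds for Hilbert-valued functions. We use (6) constantly, and usually without comment, to ignore the loss of a fixed number of derivatives.

## 1. Formulation of the problem

### 1.1 The effective equation

Let $E_r$ be the convolution kernel of $\sin(r|\nabla|)/|\nabla|$ and put
$$
m(r,k)=ik\,\langle\partial_1^2E_r,\ R(y)e^{-iky_1}\rangle=-ik\int\eta_1^2\,\frac{\sin r|\eta|}{|\eta|}\,\hat R(\eta-ke_1)\frac{d\eta}{(2\pi)^d}.
$$
The boundary value which defines $\Sigma$ is $\Sigma(k)=\frac12\int_0^\infty m(r,k)e^{ikr}dr$.

**Lemma 2.** *We have $|m|+|\partial_km|\lesssim\langle k\rangle^2\langle r\rangle^{-3}$ and*
$$
\operatorname{Re}\Sigma(k)=\frac{\pi|k|^{d+1}}{4(2\pi)^d}\int_{S^{d-1}}\omega_1^2\,\hat R(k(\omega-e_1))\,d\omega\ge0,\qquad\liminf_{|k|\to\infty}\frac{\operatorname{Re}\Sigma(k)}{k^2}\ge\nu .
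$$
*Equation (5) has a unique local solution in $H^\infty$. It is global if $\nu>0$, and $\nu>0$ if $R$ is radial and nonzero. On $[0,\tau_0]$ we have $\|zA\|\lesssim1$ and $|A|\lesssim\langle z\rangle^{-1/2}$.*

The dissipation therefore follows Rayleigh's law $|k|^{d+1}$ for long waves and acts as a viscosity on short ones.

### 1.2 Reduction to a slab

We modify the problem in two ways, neither of which is seen in $\mathcal D_\varepsilon$.

First, restrict $\xi$ to $\mathbb R\times[-L/2,L/2)^{d-1}$ and extend it periodically. From now on $V$ is built from this white noise on the cylinder $\mathbb R\times(\mathbb R/L\mathbb Z)^{d-1}$.

Second, we absorb the waves which fall behind $\mathcal D_\varepsilon$. Let $\zeta=1+c_0\tau_0$. Choose a smooth nonincreasing $\Gamma_0$, equal to $2$ on $(-\infty,-\zeta-1]$ and to $0$ on $[-\zeta,\infty)$, and set
$$
\Gamma=\varepsilon\Gamma_0(\varepsilon z),\qquad D=\partial_t+\varepsilon^2v\cdot\nabla+\Gamma .
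$$
Then $0\le\Gamma\le2\varepsilon$, and all derivatives of $\Gamma$ are $O(\varepsilon^2)$. We fix a point $z_*$ at which $\Gamma=\varepsilon^{7/4}$.

Henceforth $\mathbf U=(U,s)$, with $U=(p,v)$, solves (2)–(3) on the cylinder with this new $D$. The system is symmetrized by $\operatorname{diag}(\beta^{-1},\theta^{-1}I,1)$. By the classical theory [16, Ch. 2] it has a unique local $H^\infty$ solution. This solution has finite propagation speed, and it continues as long as $\|\mathbf U\|_{W^{1,\infty}}$ stays bounded and $\beta,\theta$ stay away from zero.

Put $K=2+\sup_{\tau\le\tau_0}\|(A,Ae_1,0)\|_{W^{1,\infty}}$. We call the solution *controlled* on $[0,t_*]\subset[0,T]$ if $\|\mathbf U(t)\|_{W^{1,\infty}}\le K$ there. Its characteristic speeds are then less than $1+c_0\varepsilon$.

**Lemma 3.** *A controlled solution is supported in $\{|x_1|\le\frac32T,\ \varepsilon z\le\zeta\}$ and satisfies $\|\mathbf U(t)\|_{H^j}\lesssim_jL^{(d-1)/2}$ for every $j$. Together with all its derivatives, it is negligible in $\{|z|\ge\ell/2\}$.*

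**Lemma 4.** *Let $\mathbf U,\mathbf U'$ be controlled solutions in the media $V,V'$, and let $\delta$ denote the unprimed quantity minus the primed one. Then*
$$
\|\delta\mathbf U(t)\|\lesssim\varepsilon\int_0^t\|\delta V\,\nabla p'\|\,dt'+\varepsilon\sup_{t''\le t}\int_0^{t''}e^{-\varepsilon(t''-t')/4}\|v'\cdot\nabla\delta V\|\,dt' .
$$

We will also use that a fixed point spends at most a time $2\ell$ in the slab. If $(\partial_t+\Gamma)g=F$, $g(0)=0$, and $F$ is negligible outside the slab, then
$$
|g(t,x)|\preceq\int_{|t'-x_1|\le\ell}|F(t',x)|\,dt' . \tag{7}
$$

### 1.3 The time-integrated interaction

On $\mathbb R^d$ let $\mathcal L(p,v)=(\operatorname{div}v,\nabla p)$. The group $S(t)=e^{-t\mathcal L}$ is unitary on every $H^j$ and propagates at speed at most one. Let $\mathcal H\subset L^2$ be the closure of the range of $\mathcal L$, and let $\mathcal B=[-L,L]^d$.

**Lemma 5.** *For $Y\in\mathcal H$,*
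$$
\sup_y\|(S(t)Y)(y)\|_{L^2_t(\mathbb R)}\lesssim\|Y\|_{H^{d-1}}^{1/2}\|\nabla_\perp Y\|_{H^{d-1}}^{1/2}\le\|Y\|_{H^d}. \tag{8}
$$
*There is an event $\mathcal X$ with $\mathbb P(\mathcal X^c)\le\exp(-C^{-1}\log^2\varepsilon)$ on which, for all $Y,Y'\in\mathcal H$ and all components $i,j$,*
$$
\Big|\int_0^\sigma\!\!\int_{\mathcal B}V\,(S(t)Y)_i\,(S(t)Y')_j\,dx\,dt\Big|\le\sigma^{1/2}|\log\varepsilon|\,\|Y\|_{H^d}\|Y'\|_{H^d}. \tag{9}
$$

The trivial bound in (9) would be of order $\sigma$. Since (9) is an operator bound, it applies to waves which depend on $V$ in an arbitrary way.

## 2. Linear waves in the slab

In this section we work on $\mathcal X$, in $\mathbb R^d$, for times in $[0,t_*]\subset[0,T]$. Let $\Pi(p,v)=(0,v)$. We consider tame functions $W,f$, supported in the intersection of the slab with $\mathcal B$, such that
$$
\partial_tW+\mathcal LW+\Gamma W+\varepsilon V\Pi\mathcal LW=f. \tag{10}
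$$
The function $Z=\mathcal LW=(Z_0,\vec Z)$, with $\vec Z=(Z_1,Z_\perp)$, takes values in $\mathcal H$ and solves
$$
\partial_tZ+\mathcal LZ+\Gamma Z+\varepsilon\mathcal L(V\Pi Z)=g,\qquad g=\mathcal Lf-[\mathcal L,\Gamma]W. \tag{11}
$$
Here $\|g\|\preceq\|f\|+\varepsilon^2\|W\|$. In integral form,
$$
Z(t)=S(t-t_0)Z(t_0)+\int_{t_0}^tS(t-t')\,\mathcal L\big(f-\Gamma W-\varepsilon V\Pi Z\big)\,dt'. \tag{12}
$$
Define
$$
e=\tfrac12\big(Z_0^2+\theta_0|\vec Z|^2\big),\qquad\mathfrak q=\tfrac12\big((Z_0-Z_1)^2+|Z_\perp|^2\big),\qquad\mathcal Q(t)=\int\mathfrak q\,dx .
$$
The quantity $\mathcal Q$ measures the energy which is not moving in the direction $e_1$. From (11),
$$
\partial_te+\operatorname{div}(\theta_0Z_0\vec Z)+2\Gamma e=O(|Z||g|),\qquad e-\theta_0Z_0Z_1=\mathfrak q+O(\varepsilon e). \tag{13}
$$

### 2.1 Waves which follow the front

**Lemma 6.** *Assume $\|W\|_{L^\infty L^2}+\|f\|_{L^1L^2}\preceq1$ and $\mathcal Q(0)\le\varepsilon$. Then, for $0<\vartheta\le1/6$,*
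$$
\int_0^{t_*}\mathcal Q\,dt\preceq\varepsilon^{-1},\qquad\sup_t\mathcal Q\preceq\varepsilon^\vartheta+\varepsilon^{-(1+\vartheta)/2}\|f\|_{L^2L^2}.
$$

**Proof.** Multiply (13) by $z+\ell$, which lies in $[0,2\ell]$ on the support. This gives
$$
\frac d{dt}\int(z+\ell)e\,dx\le-\mathcal Q+C\varepsilon\|Z\|^2+C\ell\|Z\|\|g\|,
$$
and the first bound follows by integration.

We next show that $\mathcal Q$ grows slowly. The free flow conserves $\mathcal Q=\int(\frac12|Z|^2-Z_0Z_1)$, because $\int Z_1\operatorname{div}\vec Z=0$ when $\vec Z$ is a gradient. The damping contributes $-2\int\Gamma\mathfrak q\le0$. Therefore
$$
\dot{\mathcal Q}\le\varepsilon\int_{\mathcal B}V\,\vec Z\cdot\nabla(Z_0-Z_1)\,dx+C\|Z\|\|g\|. \tag{14}
$$
On an interval $I=[t_0,t_0+\sigma]$, formula (12) gives
$$
\|Z(t)-S(t-t_0)Z(t_0)\|_{H^1}\preceq\varepsilon\sigma+\|f\|_{L^1(I;L^2)}.
$$
Replace $Z$ by this free wave in the first term on the right of (14), and apply (9) to $Z(t_0)$ and its derivatives. The integral of that term over $I$ is
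$$
\preceq\varepsilon\sigma^{1/2}+\varepsilon\sigma\big(\varepsilon\sigma+\|f\|_{L^1(I;L^2)}\big)\lesssim\varepsilon^{4/3}\sigma+\|f\|_{L^1(I;L^2)}.
$$
On a shorter interval we use the trivial bound $\varepsilon\sigma=\varepsilon^{1/3}$. Adding the increments, for $t'\le t$,
$$
\mathcal Q(t)-\mathcal Q(t')\preceq\varepsilon^{4/3}(t-t')+\varepsilon^{1/3}+(t-t')^{1/2}\|f\|_{L^2L^2}.
$$
If $t\le\varepsilon^{-1-\vartheta}$ take $t'=0$. Otherwise the first bound provides $t'\in[t-\varepsilon^{-1-\vartheta},t]$ with $\mathcal Q(t')\preceq\varepsilon^\vartheta$. Since $1/3-\vartheta\ge\vartheta$, the second bound follows. ∎

**Proposition 7.** *Assume $W(0)=0$, $\|W\|_{L^\infty L^2}+\|f\|_{L^1L^2}\preceq1$ and $\|f\|_{L^2L^2}\preceq\varepsilon^{7/12}$. Then*
$$
\|W\|_{L^\infty_{t,x}}+\sup_y\|Z(\cdot,y)\|_{L^2(0,t_*)}\preceq\varepsilon^{1/144}.
$$

**Proof.** Lemma 6 with $\vartheta=1/18$ gives $\mathcal Q\preceq\varepsilon^{1/18}$. Write $W=(W_0,\vec W)$ and $f=(f_0,\vec f)$. By (10),
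$$
(\partial_t+\Gamma)\operatorname{curl}(\vec W/\theta_0)=\operatorname{curl}(\vec f/\theta_0)-\nabla\Gamma\wedge\vec W/\theta_0 .
$$
Hence (7) and Cauchy–Schwarz yield $\|\operatorname{curl}\vec W\|\preceq\ell^{1/2}\varepsilon^{7/12}+\varepsilon\preceq\varepsilon^{1/12}$.

The field $\vec W-W_0e_1$ has divergence $Z_0-Z_1$, and its curl is bounded by $C(|\operatorname{curl}\vec W|+|Z_\perp|)$. Its gradient therefore has norm $\preceq\varepsilon^{1/36}$. Since $\nabla_\perp W_0=Z_\perp$, we obtain
$$
\|\nabla_\perp W\|\preceq\varepsilon^{1/36},\qquad\|W\|_{L^\infty}^2\lesssim\|W\|_{H^d}\|\partial_2W\|_{H^d}\preceq\varepsilon^{1/36}.
$$

Finally, fix $y$ and an interval $I$ of length at most $\varepsilon^{-71/72}$. By (12), (8) and Minkowski's inequality,
$$
\|Z(\cdot,y)\|_{L^2(I)}\preceq\varepsilon^{1/72}+\varepsilon|I|+\varepsilon^{7/12}|I|^{1/2}\lesssim\varepsilon^{1/72}.
$$
The times at which $y$ lies in the slab are covered by $\preceq\varepsilon^{-1/72}$ such intervals. Summing the squares ends the proof. ∎

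### 2.2 Localized sources

Near a localized source, the response is the free one to leading order.

**Proposition 8.** *Fix $x=(x_1,0)$. Let $I=[x_1-\ell,x_1+\ell]\cap[0,t_*]$ have left endpoint $t_0$, and let $0\le\mu\le\varepsilon^{-C}$. Assume that $W(t_0)$ is negligible, that $f=G+f^\flat$ with $G$ tame and supported in $\{|y-x|\le2\}$, and that on $I$*
$$
\|G\|_{L^2L^2}\preceq\varepsilon\mu,\qquad\|W\|_{L^\infty L^2}\preceq\varepsilon^{1/2}\mu,\qquad\|f^\flat\|_{L^\infty L^2}\preceq\varepsilon^{5/2}\mu .
$$
*Put $Z^\circ(t)=\int_{t_0}^tS(t-t')\mathcal LG\,dt'$ and $I^+=\{t\in I:x_1-t>z_*\}$. Then*
$$
\|(Z-Z^\circ)(\cdot,x)\|_{L^2(I)}\preceq\varepsilon\mu,\qquad\|(Z-Z^\circ)(\cdot,x)\|_{L^2(I^+)}\preceq\varepsilon^{7/6}\mu .
$$

**Proof.** The function $(1-\Delta)^d\mathcal LG$ belongs to $\mathcal H$ and is supported in the same ball as $G$. The dual of (8) therefore gives, for each interval $J\subset I$,
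$$
\Big\|\int_JS(-t')\mathcal LG\,dt'\Big\|\preceq\|G\|_{L^2(J;L^2)}. \tag{15}
$$
In particular $\|Z^\circ\|\preceq\varepsilon\mu$. The difference $Z-Z^\circ$ solves (11) with right-hand side
$$
\mathcal Lf^\flat-[\mathcal L,\Gamma]W-\Gamma Z^\circ-\varepsilon\mathcal L(V\Pi Z^\circ),
$$
whose norm is $\preceq\varepsilon^2\mu$. The energy identity (13) and $|I|\preceq\varepsilon^{-1}$ give
$$
\|Z\|\preceq\varepsilon\mu,\qquad\|\mathcal L(\Gamma W)\|\lesssim\varepsilon\|Z\|+\varepsilon^2\|W\|\preceq\varepsilon^2\mu. \tag{16}
$$
We now estimate the terms of (12) at the point $x$, using (8) and Minkowski's inequality. The term $f^\flat$ contributes $\preceq\varepsilon^{3/2}\mu$.

*The damping.* By (16) it contributes $\preceq\varepsilon\mu$ on $I$. To treat $I^+$, use a cutoff of unit width to write $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_2$ is supported in $\{z\le z_*\}$ and $\Gamma_1=O(\varepsilon^{7/4})$ with all its derivatives. Since $S$ propagates at speed at most one, $\Gamma_2$ contributes nothing on $I^+$. The contribution of $\Gamma_1$ is $\preceq\ell\,\varepsilon^{7/4}\varepsilon^{1/2}\mu\preceq\varepsilon^{5/4}\mu$.

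*The medium.* Divide $I$ into $\preceq\varepsilon^{-1/3}$ intervals $I_j=[t_j,t_{j+1}]$ of length $\sigma$, the last one possibly shorter. For $t\in I_j$ the term containing $V$ is, up to sign,
$$
\sum_{i<j}S(t)\Delta_i+\varepsilon\int_{t_j}^tS(t-t')\mathcal L(V\Pi Z)\,dt',\qquad\Delta_i=\varepsilon\int_{I_i}S(-t')\mathcal L(V\Pi Z)\,dt' .
$$
The integral over $[t_j,t]$, evaluated at $x$, has $L^2(I_j)$ norm $\preceq\varepsilon^2\sigma\mu=\varepsilon^{4/3}\mu$. Summing squares over $j$ gives $\varepsilon^{7/6}\mu$.

On $I_i$, by (12), (15) and (16),
$$
\|Z(t)-S(t-t_i)Z(t_i)\|\preceq\|G\|_{L^2(I_i;L^2)}+\varepsilon^2\sigma\mu .
$$
Pair $\Delta_i$ with $Y\in H^{d+1}$, and apply (9) to $Z(t_i)$ and $S(t_i)\mathcal LY$. With (6) this gives
$$
\|\Delta_i\|_{H^d}\preceq\varepsilon^2\sigma^{1/2}\mu+\varepsilon\sigma\big(\|G\|_{L^2(I_i;L^2)}+\varepsilon^2\sigma\mu\big)\lesssim\varepsilon^{5/3}\mu+\varepsilon^{1/3}\|G\|_{L^2(I_i;L^2)}.
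$$
By Cauchy–Schwarz, $\sum_i\|\Delta_i\|_{H^d}\preceq\varepsilon^{7/6}\mu$. We conclude by applying (8) to each $\Delta_i\in\mathcal H$. ∎

## 3. Self-averaging and the mean equation

We return to the nonlinear solution on the cylinder. Besides its Lipschitz norm we follow the strength of the signal received at a fixed point:
$$
\lambda_t(x_1)=\sup_{y:\,|y_1-x_1|\le2\ell}\|\nabla p(\cdot,y)\|_{L^2(0,t)},\qquad\Lambda_t=\varepsilon\|\lambda_t\|_{L^2(\mathbb R)}+\varepsilon^{5/12}\|\lambda_t\|_{L^\infty(\mathbb R)} .
$$
Let $\mathcal G_t$ be the event that the solution exists and is controlled on $[0,t]$, and that $\Lambda_t\le\varepsilon^{-c}$. We fix $t_*\le T$ and assume
$$
\mathbb P(\mathcal G_{t_*})\ge1-\exp(-|\log\varepsilon|^{3/2}). \tag{17}
$$
This assumption is removed by induction in Sect. 3.4. All constants are uniform in $t_*$.

Write $\mathcal E=\mathcal G_{t_*}\cap\mathcal X$, $\bar{\mathbb E}=\mathbb E[\,\cdot\mid\mathcal G_{t_*}]$ and $\bar{\mathbf U}=\bar{\mathbb E}\mathbf U$. By Lemma 3, events of negligible probability contribute negligibly to all the expectations below. The event $\mathcal G_{t_*}$ is invariant under translations in $x_\perp$. Hence the means depend only on $(t,x_1)$, and Lemma 3 gives
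$$
\int_{\mathbb R}\bar{\mathbb E}|\partial_x^\alpha\mathbf U(t,x)|^2\,dx_1\lesssim_\alpha1. \tag{18}
$$

To apply Sect. 2 we lift functions to $\mathbb R^d$ and multiply them by
$$
\chi=\chi_0(z/\ell)\prod_{j\ge2}\chi_0(x_j/L),
$$
where $\chi_0$ is smooth, equal to one on $[-\frac12,\frac12]$ and supported in $[-\frac34,\frac34]$. Derivatives of the first factor produce negligible terms, by Lemma 3. Derivatives of the other factors are $O(L^{-1})$. In particular, for two controlled solutions, $W=\chi\,\delta U$ solves (10) with zero initial data and
$$
f=G+f^\flat,\qquad G=-\varepsilon\chi\,(0,\delta V\,\nabla p'),\qquad\|f^\flat(t)\|\preceq\varepsilon^2\|\delta\mathbf U(t)\|. \tag{19}
$$

### 3.1 Concentration

Put $\phi(y_1)=\bar{\mathbb E}\int_0^{t_*}|\mathcal LU(t,y)|^2dt$.

**Proposition 9.** *There is an event $\mathcal E'\subset\mathcal E$ with $\mathbb P(\mathcal E\setminus\mathcal E')\le\exp(-\frac14\log^2\varepsilon)$ on which, for all $t\le t_*$ and all $y$,*
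$$
|U-\bar U|(t,y)\lesssim\varepsilon^c,\qquad\|\nabla p(\cdot,y)\|_{L^2(0,t_*)}^2\lesssim1+\phi(y_1). \tag{20}
$$
*Moreover, for every random variable $\Theta$ with $|\Theta|\le1$ and every $y$,*
$$
\big\|\bar{\mathbb E}\big[\Theta\,\partial^\alpha\nabla(p-\bar p)(\cdot,y)\big]\big\|_{L^2(0,t_*)}\lesssim_\alpha\varepsilon^c. \tag{21}
$$

**Proof.** Suppose that $\xi$ and $\xi'=\xi+h$ both belong to $\mathcal E$, with $\|h\|\le|\log\varepsilon|$. By (4), $\|\delta V\|_{H^1}\preceq1$. For $t\in[x_1,x_1+\ell]$ the slab is contained in $\{|y_1-x_1|\le2\ell\}$, so
$$
\int_{[x_1,x_1+\ell]\cap[0,t_*]}\|\delta V\,\nabla p'\|\,dt\preceq\ell^{1/2}\lambda'_{t_*}(x_1)\,\|\delta V\|_{L^2(|y_1-x_1|\le2\ell)} .
$$
Integrate in $x_1$, divide by $\ell$ and use Cauchy–Schwarz. This gives the first of the bounds
$$
\varepsilon\|\delta V\,\nabla p'\|_{L^1L^2}\preceq\varepsilon\|\lambda'_{t_*}\|_{L^2}\le\varepsilon^{-c},\qquad\varepsilon\|\delta V\,\nabla p'\|_{L^2L^2}\preceq\varepsilon\|\lambda'_{t_*}\|_{L^\infty}\le\varepsilon^{7/12-c};
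$$
the second follows from Fubini's theorem. Lemma 4 now yields $\|\delta\mathbf U\|\preceq\varepsilon^{-c}$. By (19), Proposition 7 applies to $\varepsilon^c\chi\,\delta U$. Since $1/144-c>c$, we obtain with (6)
$$
\|\delta U\|_{L^\infty_{t,x}}+\sup_y\|\partial^\alpha\nabla\delta p(\cdot,y)\|_{L^2(0,t_*)}\lesssim_\alpha\varepsilon^c. \tag{22}
$$

Let $\Phi$ be one of the following random variables:

- a component of $U(t,y)$;
- the norm $\|\nabla p(\cdot,y)\|_{L^2(0,t_*)}$;
- the integral $\int_0^{t_*}\psi(t)\,\partial^\alpha\partial_jp(t,y)\,dt$, with $\psi$ deterministic and $\|\psi\|_{L^2}\le1$.

Let $M$ be a median of $\Phi$ conditioned on $\mathcal E$. The sets $\mathcal E\cap\{\Phi\le M\}$ and $\mathcal E\cap\{\Phi\ge M\}$ have probability at least $1/4$. By the Gaussian isoperimetric inequality [5], the enlargement of such a set by the $L^2$ ball of radius $r\ge1$ has probability at least $1-e^{-(r-1)^2/2}$. Taking $r=|\log\varepsilon|$ and using (22),
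$$
\mathbb P\big(\mathcal E\cap\{|\Phi-M|>C\varepsilon^c\}\big)\le\exp(-\tfrac13\log^2\varepsilon).
$$
Consequently $|\bar{\mathbb E}\Phi-M|+\bar{\mathbb E}|\Phi-\bar{\mathbb E}\Phi|\lesssim\varepsilon^c$. Also $M^2\le4\bar{\mathbb E}\Phi^2$.

The third choice of $\Phi$ gives (21) by duality. The first two give (20) at any fixed point. By Lemma 3 all the functions in (20) have Lipschitz constants and supports of size polynomial in $\varepsilon^{-1}$. A union bound over a grid of polynomial cardinality ends the proof. ∎

### 3.2 The signal at a fixed point

**Lemma 10.** *On $\mathcal E'$ we have $\Lambda_{t_*}\preceq1$.*

**Proof.** Define $e$ and $\mathfrak q$ from $Z=\mathcal LU$, and let $\bar{\mathcal Q}(t)=\int\bar{\mathbb E}\mathfrak q\,dx_1$. On $\mathcal E$ the function $W=L^{-(d-1)/2}\chi U$ solves (10) with $\|W\|\lesssim1$ and $\|f\|\lesssim\varepsilon^2$. By (3) it has $\mathcal Q(0)\lesssim L^{-2}$. Apply Lemma 6 with $\vartheta=1/6$ and take expectations:
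$$
\int_0^{t_*}\bar{\mathcal Q}\,dt\preceq\varepsilon^{-1},\qquad\sup_t\bar{\mathcal Q}\preceq\varepsilon^{1/6}. \tag{23}
$$
By Sobolev's inequality in $x_1$ and the Hilbert-valued form of (6), also $\sup_y\bar{\mathbb E}\mathfrak q(t,y)\preceq\bar{\mathcal Q}(t)$.

The identities (13) hold for $U$ on the cylinder, with $\int\bar{\mathbb E}|g|^2dx_1\lesssim\varepsilon^4$. Average the first one and integrate it over $[0,t_*]\times\mathbb R$. By (18) this gives $\iint\Gamma\,\bar{\mathbb E}e\lesssim1$. Integrating instead over $[0,t_*]\times[y_1,\infty)$ then gives
$$
\int_0^{t_*}\bar{\mathbb E}[\theta_0Z_0Z_1](t,y)\,dt\lesssim1 .
$$
By the second identity in (13), $\phi(y_1)\lesssim1+\int_0^{t_*}\bar{\mathbb E}\mathfrak q(t,y)\,dt$. Together with (20) this shows that
$$
\lambda_{t_*}(x_1)^2\preceq1+\int_{|t-x_1|\le3\ell}\bar{\mathcal Q}(t)\,dt .
$$
Since $\lambda_{t_*}$ vanishes for $|x_1|\ge2T$, (23) gives $\|\lambda_{t_*}\|_{L^2}^2\preceq\varepsilon^{-2}$ and $\|\lambda_{t_*}\|_{L^\infty}^2\preceq\varepsilon^{-5/6}$. ∎

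### 3.3 Closure of the mean equation

For functions of $(t,x_1)$ put $|\!|\!|F|\!|\!|=\varepsilon\|F\|_{L^2([0,t_*]\times\mathbb R)}$ and
$$
\mathcal MF(t,x_1)=\int_0^t\big\langle\partial_1^2E_r(y),\ R(y)\,\partial_1F(t-r,x_1-y_1)\big\rangle\,dr .
$$
Equivalently, $\widehat{\mathcal MF}(t,k)=\int_0^tm(r,k)\hat F(t-r,k)\,dr$. By Lemma 2 and (18), $|\!|\!|\mathcal M\bar p|\!|\!|\lesssim1$.

**Proposition 11.** *We have $\bar{\mathbb E}[V\partial_1p]=\varepsilon(\mathcal M\bar p+F_1+F_2)$, where $|\!|\!|F_1|\!|\!|\preceq\varepsilon^c$, $|\!|\!|F_2|\!|\!|\preceq1$, and $F_2$ is supported in $\{z\le z_*\}$.*

**Proof.** Let $F=\varepsilon^{-1}\bar{\mathbb E}[V\partial_1p]-\mathcal M\bar p$, $F_1=F1_{z>z_*}$ and $F_2=F1_{z\le z_*}$. For $z>\ell$ the function $F$ is negligible. For $z<-\ell$ it equals $-\mathcal M\bar p$ up to a negligible error, which is acceptable in $F_2$. It remains to fix $x=(x_1,0)$ with $|x_1|\le2T$ and to estimate $F$ on the interval $I$ of Proposition 8.

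Let $\xi'$ be obtained from $\xi$ by resampling the noise in $B(x,1)$ independently. Then $V(x)$ is independent of $\xi'$, the function $\delta V$ is supported in $\{|y-x|\le2\}$, and
$$
\mathbb E[V(x)\,\delta V(y)]=R(x-y).
$$
Let $\mathbf 1$ be the indicator of the event that both noises belong to $\mathcal E$. Independence gives $\mathbb E[V(x)\,\partial_1p'(t,x)1_{\mathcal E}(\xi')]=0$. Hence, up to a negligible error,
$$
\bar{\mathbb E}[V\partial_1p](t,x)=\mathbb E[\mathbf 1\,V(x)\,\partial_1\delta p(t,x)]. \tag{24}
$$

On this event set $\mu=\|U'\|_{L^2(0,t_*;H^1(B(x,2)))}$. The sources in Lemma 4 are negligible outside $I$. So $\delta\mathbf U(t_0)$ is negligible and
$$
\|\delta\mathbf U\|\preceq\varepsilon\ell^{1/2}\mu\preceq\varepsilon^{1/2}\mu .
$$
By (19), Proposition 8 applies to $W=\chi\,\delta U$. It allows us to replace $\partial_1\delta p$ in (24) by $Z^\circ_1$.

Up to negligible errors, the pressure generated by $G$ under the free flow solves the wave equation with source $\varepsilon\operatorname{div}(\delta V\nabla p')$. Thus $Z_1^\circ(t,x)$ differs negligibly from $\varepsilon\mathcal K[\delta V\nabla p'](t)$, where
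$$
\mathcal K[H](t)=\sum_j\int_0^t\big(\partial_1\partial_jE_r*H_j(t-r)\big)(x)\,dr .
$$
For $H$ supported in $\{|y-x|\le2\}$ the integrand is $O(\langle r\rangle^{-3}\|H(t-r)\|_{H^{d+1}})$, by Sobolev's inequality for $r\le4$ and by (27) below for $r\ge4$. Hence $\|\mathcal K[H]\|_{L^2_t}\lesssim\|H\|_{L^2H^{d+1}}$.

By Leibniz' rule, (4), and (21) applied to $p'$,
$$
\big\|\mathbb E[\mathbf 1\,V(x)\,\delta V\,\nabla p']-R(x-\cdot)\nabla\bar p\big\|_{L^2H^{d+1}}\lesssim\varepsilon^c .
$$
Moreover $\mathcal K[R(x-\cdot)\nabla\bar p]=\mathcal M\bar p(\cdot,x_1)$. We have proved
$$
\|F(\cdot,x_1)\|_{L^2(I^+)}\preceq\varepsilon^c+\varepsilon^{1/6}\,\mathbb E[\mathbf 1\mu],\qquad\|F(\cdot,x_1)\|_{L^2(I)}\preceq\varepsilon^c+\mathbb E[\mathbf 1\mu].
$$
Finally $\int\mathbb E[\mathbf 1\mu^2]\,dx_1\lesssim T$ by (18). Squaring and integrating over $|x_1|\le2T$ gives the claim. ∎

**Proposition 12.** *For $t\le t_*$ we have $\|\bar U(t)-(A,Ae_1)(\varepsilon^2t,x_1-t)\|_{L^\infty}\preceq\varepsilon^c$.*

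**Proof.** By (20) and (6), all spatial derivatives of $U-\bar U$ are $\preceq\varepsilon^c$ on $\mathcal E'$. Averaging (2) gives
$$
(\partial_t+\Gamma)\bar s=-\varepsilon\bar{\mathbb E}[v\cdot\nabla V]+O(\varepsilon^2),\qquad(\partial_t+\Gamma)\bar v_\perp=-\varepsilon\bar{\mathbb E}[V\nabla_\perp p]+O(\varepsilon^2).
$$
Both right-hand sides are $\preceq\varepsilon^{1+c}$, because $\bar{\mathbb E}\nabla V$ is negligible and $\nabla_\perp\bar p=0$. By (7), $|\bar s|+|\bar v_\perp|\preceq\varepsilon^c$.

Each quadratic term in the other two averaged equations contains a factor $U$ or $\nabla U$. Bound the fluctuation of this factor in $L^\infty$ and the other factor by (18). The mean of the product then differs from the product of the means by $\preceq\varepsilon^c$ in $L^2(\mathbb R)$. The product $\bar s\,\partial_1\bar p$ has the same size. Let $\mathcal O$ denote any function with $|\!|\!|\mathcal O|\!|\!|\preceq\varepsilon^c$. Proposition 11 gives
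$$
\begin{aligned}
(\partial_t+\Gamma)\bar p+\partial_1\bar v_1&=-\varepsilon^2\big(\bar v_1\partial_1\bar p+(\gamma-1)\bar p\,\partial_1\bar v_1+\mathcal O\big),\\
(\partial_t+\Gamma)\bar v_1+\partial_1\bar p&=-\varepsilon^2\big(\bar v_1\partial_1\bar v_1+\mathcal M\bar p+F_2+\mathcal O\big).
\end{aligned}\tag{25}
$$

Let $a=\frac12(\bar p+\bar v_1)$ and $b=\frac12(\bar p-\bar v_1)$. We have $b(0)=0$. The function $(\partial_t-\partial_1+\Gamma)b$ has $L^2L^2$ norm $\preceq\varepsilon$ and is negligible outside the slab. A backward characteristic crosses the slab in time $\ell$, so
$$
\|b\|_{H^2}\preceq\ell^{1/2}\varepsilon\preceq\varepsilon^{1/2}.
$$

Now regard $a$ as a function of $(t,z)$. The averaged system (2) and (18) give $\|\partial_ta\|_{H^2}\lesssim\varepsilon$. In these variables $\mathcal Ma$ has Fourier transform $\int_0^tm(r,k)e^{ikr}\hat a(t-r,k)\,dr$. Replace $\hat a(t-r)$ by $\hat a(t)$ and extend the integral to infinity. By Lemma 2,
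$$
\|\mathcal M\bar p(t)-2\Sigma(-i\partial_z)a(t)\|\preceq\varepsilon^{1/2}+\langle t\rangle^{-2}.
$$
Adding the two equations (25), we find
$$
\partial_ta+\Gamma a+\varepsilon^2\Big(\frac{\gamma+1}2a\,\partial_za+\Sigma(-i\partial_z)a\Big)=\varepsilon^2\big(\mathcal O-\tfrac12F_2\big). \tag{26}
$$

Let $w=a-A(\varepsilon^2t,z)$, so that $w(0)=0$. In the energy estimate for $w$ we use $\operatorname{Re}\Sigma\ge0$, and we absorb the terms $\Gamma A$ and $F_2$ by the damping $2\int\Gamma w^2$. Since $\Gamma\ge\varepsilon^{7/4}$ on the support of $F_2$,
$$
\frac d{dt}\|w\|^2\lesssim\varepsilon^2\|w\|^2+\varepsilon^2\|\mathcal O\|^2+\int\Gamma A^2\,dz+\varepsilon^{9/4}\|F_2\|^2 .
$$
By Lemma 2, $\int\Gamma A^2\lesssim\varepsilon^3\|zA\|^2\lesssim\varepsilon^3$. Gronwall's lemma gives $\|w\|^2\preceq\varepsilon^{2c}+\varepsilon+\varepsilon^{1/4}$. By (6) and Sobolev's inequality, $\|w\|_{L^\infty}\preceq\varepsilon^c$. ∎

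### 3.4 Proof of Theorem 1

Assume (17). By Propositions 9 and 12, $|U-(A,Ae_1)|\preceq\varepsilon^c$ on $\mathcal E'$. Apply (7) to the equation for $s$ and use $|A|\lesssim\langle z\rangle^{-1/2}$. This gives
$$
|s|\preceq\varepsilon^2\ell+\varepsilon(\ell\varepsilon^c+\ell^{1/2})\preceq\varepsilon^c .
$$
Hence, by (6), on $\mathcal E'$ and for each fixed $j$,
$$
\sup_{t\le t_*}\|\mathbf U(t)-(A,Ae_1,0)(\varepsilon^2t,x_1-t)\|_{W^{j,\infty}}\preceq\varepsilon^c. \tag{$*$}
$$
In particular $\|\mathbf U\|_{W^{1,\infty}}\le K-1$ on $[0,t_*]$. By Lemma 10 also $\Lambda_{t_*}\le\frac12\varepsilon^{-c}$.

As long as the solution is controlled, $\partial_t\mathbf U$ is tame and $\lambda_{t+r}\le\lambda_t+Cr^{1/2}$. So there is a fixed exponent $C_*$, independent of $t_*$, such that $\mathcal E'\subset\mathcal G_{t^+}$ for $t^+=\min(t_*+\varepsilon^{C_*},T)$. We have shown that (17) implies
$$
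\mathbb P(\mathcal G_{t^+}\cap\mathcal X)\ge\mathbb P(\mathcal G_{t_*}\cap\mathcal X)-\exp(-\tfrac14\log^2\varepsilon).
$$

Start from $\mathbb P(\mathcal G_0)=1$ and iterate. The number of steps is polynomial in $\varepsilon^{-1}$. The total loss of probability, including $\mathbb P(\mathcal X^c)$, is therefore at most $\frac12\exp(-|\log\varepsilon|^{3/2})$. Thus (17) holds at every step, and $(*)$ holds with $t_*=T$ on an event of the required probability.

In $\mathcal D_\varepsilon$ the damping vanishes and the periodized medium is the original one. So $\mathbf U$ solves the unmodified problem (2)–(3) there. The lateral boundary of $\mathcal D_\varepsilon$ moves inward faster than every characteristic, which gives uniqueness by the local energy estimate. The last assertion of the theorem is part of Lemma 2. ∎

## Appendix A. Proofs of the basic estimates

### A.1 Proof of Lemma 2

For $r\le4$ the bounds on $m$ follow from its Fourier formula, because $\hat R$ is a Schwartz function. For $r\ge4$ and $|y|<3$ we have $E_r(y)=c_d(r^2-|y|^2)^{(1-d)/2}$, with $c_d=0$ in odd dimension. Hence
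$$
|\partial_i\partial_jE_r(y)|\lesssim r^{-d-1}\le r^{-3},\qquad r\ge4,\ |y|\le2, \tag{27}
$$
which gives the remaining bounds on $m$. It follows that $\Sigma\in C^1$, $|\Sigma|+|\Sigma'|\lesssim\langle k\rangle^2$ and $\Sigma(-k)=\overline{\Sigma(k)}$.

The formula for $\operatorname{Re}\Sigma$ follows from
$$
\operatorname{Im}\big(|\eta|^2-(k+i0)^2\big)^{-1}=\pi\operatorname{sgn}(k)\,\delta(|\eta|^2-k^2),
$$
and it is nonnegative because $\hat R\ge0$. On the hemisphere $\omega_1>0$ substitute $\omega_\perp=\eta_\perp/k$. Fatou's lemma gives
$$
\liminf_{|k|\to\infty}k^{-2}\operatorname{Re}\Sigma(k)\ge\frac\pi{4(2\pi)^d}\int\hat R(0,\eta_\perp)\,d\eta_\perp=\nu .
$$
This is positive if $\hat R$ is radial and nonzero.

Since $\operatorname{Re}\Sigma\ge0$, the usual energy estimates for the Burgers equation hold for (5) and for its Fourier truncations. They give local existence and uniqueness in $H^\infty$, and $\|A\|\le\|A_0\|$.

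If $\nu>0$, then $2\operatorname{Re}\Sigma\ge\nu k^2-C$. The $L^2$ identity then bounds $\int\|A\|_{H^1}^2d\tau$, and so $\int\|A\|_{L^\infty}^2d\tau$, on bounded intervals. Moreover
$$
\frac d{d\tau}\|\partial_z^jA\|^2+\nu\|\partial_z^{j+1}A\|^2\le C\|\partial_z^jA\|^2+C\|A\|_{L^\infty}\|\partial_z^jA\|\,\|\partial_z^{j+1}A\|.
$$
Young's inequality and Gronwall's lemma give global existence.

Finally let $\psi_\mu=(e^{i\mu z}-1)/\mu$ with $0<\mu\le1$. By the bound on $\Sigma'$, the commutator $[\psi_\mu,\Sigma(-i\partial_z)]$ maps $H^2$ to $L^2$ uniformly in $\mu$. Therefore
$$
\frac d{d\tau}\|\psi_\mu A\|\lesssim\|A\|_{H^2}+\|\partial_zA\|_{L^\infty}\|\psi_\mu A\|.
$$
Letting $\mu\to0$ gives $\|zA\|\lesssim1$. Then $|A(z)|^2\le2\|A\|_{L^2(|z'|\ge|z|)}\|\partial_zA\|\lesssim\langle z\rangle^{-1}$. ∎

### A.2 Proof of Lemma 3

The support property follows from the bound on the characteristic speeds. We record two $L^2$ estimates.

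Suppose $Dq+\beta\operatorname{div}w=F$ and $Dw+\theta\nabla q=F'$. Because $V$ does not depend on time, $\partial_t\beta$ and $\partial_t\theta$ are $O(\varepsilon^2)$. Hence
$$
\frac d{dt}\int\Big(\frac{q^2}\beta+\frac{|w|^2}\theta\Big)dx\lesssim\varepsilon^2\|(q,w)\|^2+\|(q,w)\|\,\|(F,F')\|. \tag{28}
$$

Suppose next that $Dg=F$, $g(0)=0$, and $g$ vanishes for $\varepsilon z\ge\zeta$. The weight $\omega=\exp\max(\varepsilon z,-\zeta-1)$ is comparable to one on the support of $g$, and $\partial_t\omega-2\Gamma\omega\le-\varepsilon\omega$. So
$$
\frac d{dt}\int\omega g^2\le-\frac\varepsilon2\int\omega g^2+2\int\omega|gF|,
$$
which gives
$$
\|g(t)\|\lesssim\int_0^te^{-\varepsilon(t-t')/4}\|F(t')\|\,dt'. \tag{29}
$$

*Higher derivatives.* Fix $N\ge1$. Call *admissible* a product of spatial derivatives of components of $\mathbf U$, with a coefficient bounded together with its derivatives, which has at most $N+1$ derivatives in total and at most $N$ on each factor. By the Gagliardo–Nirenberg inequalities, whose constants are uniform in $L$, an admissible product has norm $\lesssim_K\|\mathbf U\|_{H^N}$.

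Using (2) repeatedly, $\partial_t^j\mathbf U$ is a sum of products with at most $j$ derivatives in total, and
$$
\|\partial_t^jU-(-\mathcal L)^jU\|\lesssim\varepsilon\|\mathbf U\|_{H^N},\qquad j\le N. \tag{30}
$$
Apply $\partial_t^j$, $j\le N$, to the first two equations of (2). In each commutator term a time derivative falls on $\varepsilon^2\mathbf U$ or on $\Gamma$. These terms are therefore $\varepsilon^2$ times admissible products, and (28) applies.

Let $\Omega=\operatorname{curl}(v/\theta_0)$. We have
$$
D(v/\theta_0)=-\nabla p-\varepsilon^2(s/\theta_0)\nabla p+\varepsilon^2(v\cdot\nabla\theta_0^{-1})\,v .
$$
Taking the curl removes all second derivatives of $p$. So $D\Omega$ is $\varepsilon^2$ times a sum of products of at most two factors, each with at most one derivative. For $|\alpha|\le N-1$ it follows that $D\partial^\alpha\Omega$ is $\varepsilon^2$ times a sum of admissible products. Altogether
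$$
\mathsf E=\sum_{j\le N}\int\Big(\frac{|\partial_t^jp|^2}\beta+\frac{|\partial_t^jv|^2}\theta\Big)dx+\|\Omega\|_{H^{N-1}}^2
\qquad\text{satisfies}\qquad\dot{\mathsf E}\lesssim\varepsilon^2\|\mathbf U\|_{H^N}^2 .
$$

By Plancherel's theorem and (30),
$$
\|U\|_{H^N}\lesssim\sum_{j\le N}\|\mathcal L^jU\|+\|\operatorname{curl}v\|_{H^{N-1}}\lesssim\mathsf E^{1/2}+\varepsilon\|\mathbf U\|_{H^N}.
$$
For $|\alpha|\le N$ we have $\|D\partial^\alpha s\|\lesssim\varepsilon\|U\|_{H^N}+\varepsilon^2\|\mathbf U\|_{H^N}$, so (29) gives
$$
\|s(t)\|_{H^N}\lesssim\sup_{[0,t]}\big(\|U\|_{H^N}+\varepsilon\|\mathbf U\|_{H^N}\big).
$$
Thus $\sup_{[0,t]}\|\mathbf U\|_{H^N}^2\lesssim\sup_{[0,t]}\mathsf E$ for small $\varepsilon$. Since $\mathsf E(0)\lesssim L^{d-1}$ and $\varepsilon^2t\le\tau_0$, Gronwall's lemma gives the $H^N$ bound.

*Decay behind the slab.* Let $\omega_1=\exp\max(-\varepsilon z-\zeta-1,0)$, and repeat the proof of (28) for $(p,v)$ with the weight $\omega_1$. Its derivatives contribute at most $3\varepsilon$ times the weighted energy density. They do so only where the damping contributes $-4\varepsilon$ times this density. Hence $\|\omega_1^{1/2}U\|\lesssim L^{(d-1)/2}$. The same computation for $s$ gives $\|\omega_1^{1/2}s\|\lesssim\varepsilon TL^{(d-1)/2}$.

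Since $\omega_1^{-1}$ is negligible for $z\le-\ell/4$, so is the $L^2$ norm of $\mathbf U$ in that region. A cutoff, (6) and Sobolev's inequality give the last assertion. ∎

### A.3 Proof of Lemma 4

With $D,\beta,\theta$ those of the unprimed solution,
$$
\begin{aligned}
D\,\delta p+\beta\operatorname{div}\delta v&=-\varepsilon^2\delta v\cdot\nabla p'-(\gamma-1)\varepsilon^2\delta p\,\operatorname{div}v',\\
D\,\delta v+\theta\nabla\delta p&=-\varepsilon^2\delta v\cdot\nabla v'-(\varepsilon\,\delta V+\varepsilon^2\delta s)\nabla p',\\
D\,\delta s&=-\varepsilon^2\delta v\cdot\nabla s'-\varepsilon\,\delta v\cdot\nabla V-\varepsilon\,v'\cdot\nabla\delta V,
\end{aligned}
$$
and the initial data vanish. Let $J(t)$ be the right-hand side in the statement, which is nondecreasing. By (29) and (28),
$$
\|\delta s(t)\|\lesssim\sup_{[0,t]}\|\delta U\|+J(t),\qquad\sup_{[0,t]}\|\delta U\|\lesssim\varepsilon^2\int_0^t\|\delta\mathbf U\|\,dt'+J(t).
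$$
Gronwall's lemma ends the proof. ∎

### A.4 Proof of Lemma 5

On $\mathcal H$ we have $S(t)=\sum_\pm e^{\pm it|\nabla|}\Pi_\pm$, where the $\Pi_\pm$ are Fourier multipliers by orthogonal projections. Let $P_\mu$ restrict to frequencies with $\mu/2<|\eta_\perp|\le\mu$, for $\mu\in2^{\mathbb Z}$. On every sphere centered at the origin this set has surface measure $\lesssim\mu^{d-1}$. Plancherel's theorem in $t$ and Cauchy–Schwarz on each sphere give
$$
\|(S(t)P_\mu Y)(y)\|_{L^2_t}\lesssim\mu^{\frac{d-1}2}\|P_\mu Y\|\lesssim\min\big(\mu^{1/2}\|Y\|_{H^{d-1}},\ \mu^{-1/2}\|\nabla_\perp Y\|_{H^{d-1}}\big).
$$
The last step uses $d\ge2$. Summing over $\mu$ proves (8).

For (9), divide $\mathcal B$ into unit cubes $Q$. Define $T_Q:\mathcal H\to L^2([0,\sigma]\times Q)$ by $T_QY=1_QS(t)\langle\nabla\rangle^{-d}Y$. Then
$$
\|T_Q\|\lesssim1,\qquad\sum_QT_Q^*T_Q\le\sigma,\qquad\operatorname{tr}T_Q^*T_Q\lesssim\sigma .
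$$
These follow respectively from (8), from unitarity, and from $\langle\eta\rangle^{-d}\in L^2$.

We must bound the norm of $X=\sum_QX_Q$, where $X_Q=T_Q^*V\mathsf e_{ij}T_Q$ and $\mathsf e_{ij}$ is a matrix unit. Each $X_Q$ is centered, and
$$
X_QX_Q^*+X_Q^*X_Q\le C\,T_Q^*T_Q .
$$
The region of noise on which $X_Q$ depends meets only a bounded number of the other such regions. The cubes can therefore be split into a bounded number of families, in each of which the $X_Q$ are independent.

The noncommutative Khintchine inequality [15] states that, for independent signs $\epsilon_Q$, fixed operators $X_Q$ and $q\ge2$,
$$
\Big(\mathbb E\Big\|\sum\epsilon_QX_Q\Big\|_{S_q}^q\Big)^{1/q}\le C\sqrt q\,\Big\|\Big(\sum X_QX_Q^*+X_Q^*X_Q\Big)^{1/2}\Big\|_{S_q},
$$
where $S_q$ is the Schatten class. Symmetrize and apply it in each family:
$$
(\mathbb E\|X\|^q)^{1/q}\lesssim\sqrt q\,\Big(\sigma^{q/2-1}\sum_Q\operatorname{tr}T_Q^*T_Q\Big)^{1/q}\lesssim\sqrt{q\sigma}\,L^{d/q}.
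$$
Take $q=C^{-1}\log^2\varepsilon$ with $C$ large. Then $L^{d/q}\to1$, and Markov's inequality gives $\mathbb P(\|X\|>\sigma^{1/2}|\log\varepsilon|)\le e^{-q}$. A union bound over $i,j$ ends the proof. ∎
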